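\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{tr\,deg}

\begin{document}

\title[Equations with simple characteristics]
{Entire solutions of algebraic differential equations
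with simple characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an algebraic differential equation of any order and degree
whose Wiman--Valiron characteristic polynomials have only simple nonzero
roots. We prove that each of its entire solutions satisfies a linear
differential equation with polynomial coefficients, and is an exponential
polynomial if the equation is autonomous. Both statements fail for double
roots. The same method determines all entire functions $f$ such that
$f$ and $f^{(k)}$ are algebraically dependent over $\C(z)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Malmquist's theorem of 1913 \cite{Mal13} implies that an equation
$y'=R(z,y)$, with $R$ rational, has a transcendental entire solution only
if it is linear. For a general algebraic differential equation
\begin{equation}\label{eq:ade}
 P(z,y,y',\dots,y^{(n)})=0,\qquad 0\neq P\in\C[z,Y_0,\dots,Y_n],
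\end{equation}
nothing of this kind holds without a hypothesis. The function $\exp e^z$
and the Weierstrass sigma function satisfy such equations, and neither is
\emph{holonomic}, that is, a solution of a nontrivial homogeneous linear
equation with polynomial coefficients.

The classical tool for entire solutions of \eqref{eq:ade} is
Wiman--Valiron theory \cite{Val23,Wit55,Hay96}. Let $d$ be the degree of
$P$ in $Y_0,\dots,Y_n$, and let $P_d$ be the part of degree $d$. For
$\sigma>0$, give $z$ the weight $1$ and $Y_j$ the weight $j(\sigma-1)$.
Let $P_{d,\sigma}$ be the sum of the terms of highest weight in $P_d$.
The \emph{characteristic polynomials} of the equation are
\[
 \chi_\sigma(\lambda)=P_{d,\sigma}(1,1,\lambda,\dots,\lambda^n).
\]
Only finitely many different polynomials arise. If none of them vanishes
identically, they give a finite list of possible orders and types of
entire solutions. The theory does not say which functions these
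solutions are.

That question has been answered for special families. The best known is
the higher order Briot--Bouquet equation $F(y,y^{(k)})=0$. Its solutions
with a pole were found by Eremenko, Liao and Ng \cite{ELN09}. The entire
case was settled in 2026 by Eremenko, Ng and Zhang \cite{ENZ26} and,
independently, by Marques \cite{Mar26}: a transcendental entire solution
is a Laurent polynomial in $e^{cz}$ or satisfies $y^{(k)}=ay+b$. Earlier,
Yanchenko \cite{Yan22} had treated the case where the leading form of $F$
has distinct factors. His theorem of 2024, described in
\cite[Section~1.2]{Mar26}, allows general terms of lower degree when
$P_d=\prod_j(Y_k-\alpha_jY_0)$ with distinct $\alpha_j$. For related
results in orders one and two, see \cite{YP19,Yan21}.

Here we make no assumption on the shape of the equation. We say that
\eqref{eq:ade} has \emph{simple characteristics} if, for every
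$\sigma>0$, the polynomial $\chi_\sigma$ is not identically zero and its
nonzero roots are simple. Our main theorem is the following.

\begin{thm}\label{thm:main}
If \eqref{eq:ade} has simple characteristics, then all its entire
solutions are holonomic. If, in addition, $P$ does not depend on $z$,
then they are exponential polynomials $\sum p_j(z)e^{\mu_jz}$ with
$p_j\in\C[z]$.
\end{thm}

The terms of degree less than $d$ are unrestricted, and no growth
condition is assumed. Examples in Section~\ref{sec:classification} show
that both conclusions become false if double roots are admitted. The
hypothesis holds for an explicit Zariski open set of equations of any
given order and degrees, and for these we obtain all meromorphic
solutions.

\begin{cor}\label{cor:generic}
Let $n,d\geq1$, let $s=\deg_zP_d$, and let $H$ be the coefficient of $z^s$
in $P_d$. If $H(1,\lambda,\dots,\lambda^n)$ has $nd$ distinct nonzero
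roots, then every meromorphic solution of \eqref{eq:ade} is holonomic.
If, in addition, $P$ does not depend on $z$, it is an exponential
polynomial.
\end{cor}

The method also applies to Briot--Bouquet equations with variable
coefficients,
\begin{equation}\label{eq:bb}
 F(z,y,y^{(k)})=0,\qquad 0\neq F\in\C[z,X,Y],\quad k\geq1,
\end{equation}
whether or not their characteristics are simple.

\begin{thm}\label{thm:bb}
A transcendental entire function $f$ satisfies an equation \eqref{eq:bb}
if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $f^{(k)}=af+b$ with $a,b\in\C(z)$;
\item[(ii)] $f=\sum_{j=0}^m a_ju^j$, where $u'=au+b$;
\item[(iii)] $f=\sum_{j=-m}^m a_ju^j$, where $u'=au$ and $u\neq0$.
\end{enumerate}
In \textup{(ii)} and \textup{(iii)}, the coefficients $a,b,a_j$ are
algebraic functions. If $F$ does not depend on $z$, all coefficients can
be taken constant.
\end{thm}

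The last sentence is the theorem of \cite{ENZ26,Mar26}, which our proof
does not use. Solutions with infinitely many poles are not treated here.

Several ideas come from earlier work. We learned from \cite{ENZ26,Mar26}
to use the Laplace--Borel transform in this problem, and the argument with
an edge of a polygon in Section~\ref{sec:classification} is an algebraic
version of theirs. Our exponential expansions are transseries of the kind
studied by \'Ecalle and by Costin \cite{Cos98}. Lemma~\ref{lem:descent}
is a linear counterpart of a theorem of Chatzidakis \cite{Cha12} on
internality over an intersection, and the chain argument in its proof is
standard in model theory.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:reduction} finds one sector in which the logarithmic
derivative of a solution has a simple asymptotic form, and reduces the
problem to Proposition~\ref{prop:key}. Section~\ref{sec:borel} recalls
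the summation of divergent series and confines the frequencies of an
exponential expansion to a strip. Section~\ref{sec:rigidity} shows that
such expansions exist and are finite in a dense set of directions.
Section~\ref{sec:descent} turns them into one linear equation over
$\C(z)$. Section~\ref{sec:classification} contains the proofs of
Corollary~\ref{cor:generic} and Theorem~\ref{thm:bb}, and the examples.

\section{Growth of entire solutions and reduction of the problem}
\label{sec:reduction}

Let $\K$ be the field of algebraic functions, regarded as convergent
Puiseux series at infinity. Until Proposition~\ref{prop:key}, $f$ is a
transcendental entire solution either of \eqref{eq:ade} with simple
characteristics, or of \eqref{eq:bb}.

In the second case we take $F$ irreducible. For a large integer $C$, the
leading coefficient and the discriminant of $F$ with respect to $Y$ have
no zeros in the domain $|z|>C$, $|X|>|z|^C$. This domain is a product of
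punctured discs in the coordinates $1/z$ and $z^C/X$. Hence, for some $N$,
the roots of $F=0$ are given there by convergent series
\begin{equation}\label{eq:puiseux}
 Y=\sum_{j\geq j_0}c_j(z)X^{1-j/N},\qquad c_j\in\K,\quad c_{j_0}\neq0.
\end{equation}
After increasing $C$, the part with $j\geq m$ is
$O(|z|^{C_m}|X|^{1-m/N})$ for some constant $C_m$.

The first lemma is classical.

\begin{lem}\label{lem:growth}
The function $f$ has rational order $\rho>0$ and finite positive type.
If the equation is autonomous, then $\rho=1$.
\end{lem}

\begin{proof}
Let $M(r)$ be the maximum modulus and $\nu=\nu(r)$ the central index.
By Wiman--Valiron theory \cite{Wit55}, for $r$ outside a set $E$ of finite
logarithmic measure we have $\nu\leq(\log M(r))^2$, and
$f^{(j)}/f\sim(\nu/z)^j$ at the points of maximum modulus. We claim that
for all large $r\notin E$,
\begin{equation}\label{eq:index}
 \nu(r)\asymp r^\sigma\quad\text{for some $\sigma$ in a fixed finite set
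 of positive rationals.}
\end{equation}

Divide \eqref{eq:ade} by $f^d$. The terms of lower degree become smaller
than every power of $r$. A term $cz^aY_0^{i_0}\cdots Y_n^{i_n}$ of $P_d$
becomes $(c+o(1))z^{a-b}\nu^b$, where $b=\sum ji_j$. Suppose that along a
sequence of radii one pair $(a,b)$ dominates all the others. Then the
coefficients $c$ belonging to this pair have sum zero. For
$\sigma=\log\nu/\log r$, with $r$ a large member of the sequence, this
pair is the only one of highest weight. Thus $\chi_\sigma\equiv0$, which
is excluded. So two different pairs always give comparable values of
$r^{a-b}\nu^b$. As $\nu\to\infty$, this gives \eqref{eq:index}.

For \eqref{eq:bb}, we get $(\nu/z)^k\sim c_{j_0}(z)f^{-j_0/N}$ on one of
the branches \eqref{eq:puiseux}. The left side has modulus $M(r)^{o(1)}$,
so $j_0=0$, and \eqref{eq:index} follows again. For an autonomous equation
of either kind, only $\sigma=1$ is possible.

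Let $\rho$ be the largest $\sigma$ that occurs for arbitrarily large $r$.
Since $\nu$ is monotone, $\nu(r)=O(r^\rho)$ for all large $r$, and so
$\log M(r)=O(r^\rho)$. The type is positive because
$\log M(er)\geq\nu(r)$ for large $r$.
\end{proof}

From now on we use the notation
\[
 \zeta=z^\rho/\rho,\qquad D=d/d\zeta,\qquad
 \tau=\limsup_{r\to\infty}\frac{\log M(r)}{r^\rho/\rho},
\]
and regard $f$ as a function on the Riemann surface of $\log\zeta$.
A \emph{sector} is a set $\{\arg\zeta\in J,\ |\zeta|>R\}$, where
$J\subset\R$ is a bounded open interval. Estimates in a sector are
uniform in closed subsectors. We have
\begin{equation}\label{eq:change}
 f^{(j)}=z^{j(\rho-1)}\Bigl(D^jf+\sum_{0<i<j}c_{ij}\zeta^{i-j}D^if\Bigr),
 \qquad c_{ij}\in\C.
\end{equation}

\begin{lem}\label{lem:sector}
Let $H\in\C[Y_0,\dots,Y_n]$ be a form such that
$\chi(\lambda)=H(1,\lambda,\dots,\lambda^n)$ is not identically zero and
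has only simple nonzero roots. Suppose that
\begin{equation}\label{eq:limit}
 H(1,Df/f,\dots,D^nf/f)\longrightarrow0
\end{equation}
along every sequence $\zeta\to\infty$ on which
$|f|\geq e^{\tau|\zeta|/2}$, while $\arg\zeta$ and the ratios $D^jf/f$ are
bounded. Then there is a sector in which $|f|\geq e^{\tau|\zeta|/2}$ and
$Df/f$ tends to a nonzero root of $\chi$.
\end{lem}

\begin{proof}
After a rotation of $\zeta$, there are points $\zeta_m\to\infty$ with
$\arg\zeta_m\to0$ and $\log|f(\zeta_m)|\sim\tau|\zeta_m|$. Put
$g=e^{-\tau\zeta}f$, and let $\Delta(a,s)$ be the closed disc with centre
$a$ and radius $s$.

Let $\ell\geq1$. Call a point $a$ \emph{flat} if $|\arg a|\leq1$,
$|f(a)|\geq e^{\tau|a|/2}$, and $|g|\leq e|g(a)|$ in $\Delta(a,\ell)$.
At a flat point, Cauchy's estimates give $|D^jg/g|\leq e\,j!\,\ell^{-j}$,
so that $D^jf/f=\tau^j+j\tau^{j-1}Dg/g+O(\ell^{-2})$. By
\eqref{eq:limit},
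\begin{equation}\label{eq:flat}
 |\chi(\tau)+\chi'(\tau)Dg/g|\leq C\ell^{-2}
\end{equation}
at all sufficiently distant flat points, with $C$ independent of $\ell$.

Let $\delta>0$ be small, depending on $\ell$. Consider a point $\zeta_0$
such that
\begin{equation}\label{eq:start}
 t=|\zeta_0|\ \text{is large},\qquad |\arg\zeta_0|\leq\delta,\qquad
 \log|g(\zeta_0)|\geq-\delta^2t.
\end{equation}
All but finitely many $\zeta_m$ qualify. Fix
$a\in\Delta(\zeta_0,\delta t)$ and put $b(s)=\log\max_{\Delta(a,s)}|g|$.
Since $\log|g|\leq\tau(|\zeta|-\Rea\zeta)+o(|\zeta|)$,
\[
 -\delta^2t\leq b(\delta t)\leq b(3\delta t)\leq C_1\delta^2t,
\]
where $C_1$ depends only on $\tau$. For small $\delta$, the pigeonhole
principle gives $s_0\in[\delta t,3\delta t-2\ell]$ with
$b(s_0+2\ell)\leq b(s_0)+1$. Also, $|f|\geq e^{\tau|\zeta|/2}$ at every
point of $\Delta(a,3\delta t)$ where $\log|g|\geq-4\delta t$. Hence a
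maximum point of $|g|$ on $|\zeta-a|=s_0$ is flat, and \eqref{eq:flat}
gives $\chi(\tau)=O(1/\ell)$. As $\ell$ is arbitrary, $\chi(\tau)=0$.

The root $\tau$ is simple. By \eqref{eq:flat}, we can now fix $\ell$ so
large that $|Dg/g|\leq1/(2\ell)$ at all distant flat points, and that
$\chi$ has no other root in $\Delta(\tau,1/\ell)$. Let $s_1$ be the least
number in $[0,s_0]$ such that
\[
 b(s+\ell)\leq b(s)+1\qquad\text{for }s_1\leq s\leq s_0+\ell.
\]
For these $s$ we have $b(s)\geq b(s_0)-s_0-1\geq-4\delta t$, so the
maximum points on $|\zeta-a|=s$ are flat. The function $b$ is locally
Lipschitz for $s>0$, and $b'(s)$ does not exceed the value of $|Dg/g|$ at
a maximum point. If $s_1>0$, we obtain $b(s_1+\ell)\leq b(s_1)+1/2$, which
contradicts the minimality of $s_1$. Thus $s_1=0$, and $a$ itself is flat.

We have shown that $w=Df/f$ satisfies $|w-\tau|\leq1/(2\ell)$ in
$\Delta(\zeta_0,\delta t)$. In $\Delta(\zeta_0,\delta t/2)$ the
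derivatives of $w$ are then $O(1/t)$. So \eqref{eq:limit} gives
$\chi(w)=o(1)$, and hence $w=\tau+o(1)$, as $t\to\infty$. In particular,
$|Dg/g|\leq\delta^2$ in this disc. Therefore \eqref{eq:start} passes from
$\zeta_0$ to $s\zeta_0$ for $1\leq s\leq1+\delta/2$, and by induction for
all $s\geq1$. The corresponding discs cover the required sector.
\end{proof}

Both of our equations now take a common form. We write $\K\{W\}$ for the
ring of differential polynomials in $W$, with respect to $D$.

\begin{prop}\label{prop:reduction}
The function $f$ has the following property.
\begin{itemize}
\item[(R)] In some sector $\Sigma$ we have $|f|\geq e^{\tau|\zeta|/2}$,
the function $w=Df/f$ tends to a number $\lambda\neq0$, and
\begin{equation}\label{eq:normal}
 Q(w)=\sum_{j\geq1}Q_j(w)f^{-j/N}.
\end{equation}
Here $Q,Q_j\in\K\{W\}$ have bounded orders, and the remainder after $m$
terms is $O(e^{-A_m|\zeta|})$ with $A_m\to\infty$. The coefficients of
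$Q$ have finite limits at infinity. Replacing them by their limits, and
the derivatives of $W$ by zero, gives a polynomial $\chi(W)$ for which
$\lambda$ is a simple root.
\end{itemize}
For an autonomous equation, $Q$ and the $Q_j$ have constant coefficients.
\end{prop}

\begin{proof}
For \eqref{eq:ade}, let $p$ be the weight of $P_{d,\rho}$. Substitute
\eqref{eq:change} and divide by $z^pf^d$. This proves \eqref{eq:limit} for
$H=P_{d,\rho}(1,Y_0,\dots,Y_n)$. In the sector of Lemma~\ref{lem:sector},
the divided equation is \eqref{eq:normal}, with $N=1$, a finite sum, and
$\chi=\chi_\rho$.

For \eqref{eq:bb}, let $e_1,\dots,e_s$ be the distinct finite nonzero
limits of $z^{-k(\rho-1)}c_0(z)$ on the branches \eqref{eq:puiseux} with
$j_0=0$. Along a sequence as in Lemma~\ref{lem:sector}, with $n=k$,
\[
 D^kf/f=(1+o(1))z^{-k(\rho-1)}c_{j_0}(z)f^{-j_0/N}+o(1).
\]
The only possible limit points are $0,e_1,\dots,e_s$. So the lemma applies
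with $H=Y_k\prod_i(Y_k-e_iY_0)$. In the resulting sector, one branch
\eqref{eq:puiseux} holds identically, and $D^kf/f\to\lambda^k\neq0$ shows
that $j_0=0$. Dividing this branch by $z^{k(\rho-1)}f$, we get
\eqref{eq:normal} with $\chi(W)=W^k-\lambda^k$.
\end{proof}

Polynomial solutions satisfy the conclusions of Theorem~\ref{thm:main}.
That theorem is therefore a consequence of the next statement, which is
proved in Sections~\ref{sec:borel}--\ref{sec:descent}.

\begin{prop}\label{prop:key}
Let $f$ be a differentially algebraic entire function of rational order
$\rho>0$ and finite positive type, with property \textup{(R)}. Then $f$ is
holonomic. If $\rho=1$ and $Q,Q_j$ have constant coefficients, then $f$ is
an exponential polynomial.
\end{prop}

\section{Summation and the Laplace--Borel transform}\label{sec:borel}

Let $u$ be holomorphic and of exponential type in a sector containing the
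direction $\theta$. Its indicator is
\[
 \gamma_\theta(u)=\limsup_{t\to\infty}t^{-1}\log|u(te^{i\theta})|.
\]
For a vector we take the maximum over the components. By the
Phragm\'en--Lindel\"of theory \cite[Chapter~5]{Boa54}, the indicator is
either finite and continuous or identically $-\infty$, and the upper bound
which it gives is locally uniform in $\theta$. In particular,
$\gamma_\theta(Du)\leq\gamma_\theta(u)$.

We call $u$ \emph{negligible} if $u=O(\exp(-|\zeta|^\kappa))$ for some
$\kappa>1$. Put $I_\theta=[\theta-\pi/2,\theta+\pi/2]$.
A \emph{quasi-function} on $I_\theta$ is a finite family of functions of
exponential type, in sectors whose directions cover $I_\theta$, with
negligible differences on the overlaps. Quasi-functions can be added,
multiplied and differentiated.

Let $\F$ be the field of those formal Puiseux series in $1/\zeta$ which
satisfy an algebraic differential equation. It contains $\K$ and is
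algebraically closed. Let $\V$ be the differential ring of finite sums of
formal terms
\[
 e^{q}\zeta^\alpha(\log\zeta)^j\hat c,\qquad
 \hat c\in\F,\quad\alpha\in\C,\quad j\geq0,
\]
where $q$ is a linear combination of positive rational powers of $\zeta$.
The coefficient $\mu$ of $\zeta$ in $q$ is the \emph{frequency} of the
term, and $\Rea(\mu e^{i\theta})$ is its \emph{height} in the direction
$\theta$. The terms with $\deg q\leq1$ span a subring $\U$, and those with
$\deg q<1$ span a subring $\U_0$. Thus
$\U=\bigoplus_\mu e^{\mu\zeta}\U_0$. We use three known results.

\begin{itemize}
\item[(A)] \emph{Formal solutions} \cite[Chapter~3]{PS03}. The ring $\V$
is a domain, and its fraction field has constants $\C$. Every nonzero
$L\in\F[D]$ maps each space $e^q\zeta^\alpha\F[\log\zeta]$ onto itself.
It has a fundamental system of solutions, each lying in one such space,
whose Wronskian is invertible in $\V$.

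\item[(B)] \emph{Multisummability} \cite{Bra92,RS94,MR92}. Every
$\hat c\in\F$ is multisummable in all directions $\theta$ outside a
discrete set. Its sum $S_\theta\hat c$ is holomorphic in a sector
containing $\theta$. The series summable in the direction $\theta$ form a
differential $\K$-algebra, and $S_\theta$ is a homomorphism of
differential $\K$-algebras. The sum is a member of a quasi-function on
$I_\theta$, all of whose members are asymptotic to $\hat c$.

\item[(C)] \emph{The relative Watson lemma} \cite{MR92},
\cite[Chapter~7]{PS03}. If all members of a quasi-function on $I_\theta$
are $O(e^{-\varepsilon|\zeta|})$ for some $\varepsilon>0$, then they are
negligible.
\end{itemize}

Statement (A) is usually given for the field of all Puiseux series. The
series that occur in the solutions lie in $\F$, as one sees by applying
the automorphisms $\log\zeta\mapsto\log\zeta+m$ and descending on the
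power of the logarithm. The last sentence of (B) is part of the definition
of multisummability in \cite{MR92}, once $1$ is included among the levels.

An element of $\V$ is called summable if its coefficients $\hat c$ are,
and $S_\theta$ acts on it term by term. When an expression with
coefficients in $\F$ is applied to functions near the direction $\theta$,
these coefficients are replaced by their sums.

\begin{lem}\label{lem:watson}
\textup{(a)} A quasi-function $u$ on $I_\theta$ with
$\gamma_\theta(u)=-\infty$ is negligible. If it consists of a single
function, it is zero.

\textup{(b)} If $0\neq\hat a\in\U$ is summable in the direction $\theta$,
then $\gamma_\theta(S_\theta\hat a)$ is the largest height of its terms.
\end{lem}

\begin{proof}
(a) Passing through the overlaps, we find that every member has indicator
$-\infty$, so (C) applies. A single function that decays exponentially in
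a sector of opening greater than $\pi$ is zero.

(b) On all but finitely many rays near $\theta$, one exponential $e^q$ in
$\hat a$ dominates the others by more than any power of $t=|\zeta|$. Its
coefficient has the form
$t^s(\log t)^j\bigl(\sum c_\nu t^{i\beta_\nu}+o(1)\bigr)$, with distinct
real $\beta_\nu$ and nonzero $c_\nu$. The finite sum does not tend to
zero. This proves the assertion on these rays, and continuity gives it
at $\theta$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $0\neq L\in\F[D]$. For all $\theta$ outside a countable set the
following holds. If $u$ is of exponential type near the direction $\theta$
and $\gamma_\theta(Lu)\leq\beta\in\R$, then there is $C\in\U$ such that
$LC=0$, all terms of $C$ have heights in $(\beta,\gamma_\theta(u)]$, and
$\gamma_\theta(u-S_\theta C)\leq\beta$.
\end{lem}

\begin{proof}
If $L$ has order zero, take $C=0$. Otherwise choose a fundamental system
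$\hat u_j$ as in (A), with exponentials $e^{q_j}$. Choose $\theta$ so that
$L$, the reciprocal of its leading coefficient, the Wronskian matrix and
its inverse are summable. We also require that
\[
 p_j=\lim_{t\to\infty}\frac{d}{dt}\Rea q_j(te^{i\theta})
\]
be infinite whenever $\deg q_j>1$.

Put $u_j=S_\theta\hat u_j$. Variation of constants gives $u=\sum c_ju_j$,
where $c_j$ is a linear combination of $u,Du,\dots$, and $Dc_j$ is a
multiple of $Lu$. In both expressions the coefficients are
$O(|\zeta|^A|e^{-q_j}|)$ for some $A$. If $p_j\leq\beta$, integration along
the ray from a finite point gives $c_ju_j=O(e^{(\beta+\varepsilon)t})$ for
every $\varepsilon>0$. If $p_j>\beta$, then $c_j$ has a limit $c_j^*$, and
integration from infinity gives the same bound for $(c_j-c_j^*)u_j$. If
also $p_j>\gamma_\theta(u)$, then $c_j^*=0$. So we may take
$C=\sum c_j^*\hat u_j$, summed over $\beta<p_j\leq\gamma_\theta(u)$.
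\end{proof}

Consider now a formal series $\hat y=\sum_\mu e^{\mu\zeta}\hat a_\mu$,
where the $\hat a_\mu\in\U_0$ are summable in the direction $\theta$. Its
\emph{spectrum} is the set of $\mu$ with $\hat a_\mu\neq0$. Assume that
for each real $\beta$ only finitely many points of the spectrum have
height greater than $\beta$, and let $\hat y^{>\beta}\in\U$ be the
corresponding finite sum. We write
\[
 y\equiv_\beta\hat y\qquad\text{if}\qquad
 \gamma_\theta\bigl(y-S_\theta\hat y^{>\beta}\bigr)\leq\beta.
\]
If this holds for all $\beta$, we call $\hat y$ an \emph{expansion} of $y$
in the direction $\theta$. The next proposition uses the fact that
$\log|f|\leq(\tau+o(1))|\zeta|$ in all directions.

\begin{prop}\label{prop:strip}
The spectrum of an expansion of $f$ in the direction $\theta$ lies in the
strip $|\Ima(\mu e^{i\theta})|\leq\tau$.
\end{prop}

\begin{proof}
We may assume $\theta=0$. Put
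\[
 \B u(\xi)=\int_{t_0}^\infty e^{-\xi t}u(t)\,dt .
\]
A change of $t_0$, or a negligible change of $u$, alters $\B u$ by an
entire function. By turning the ray of integration through the angles in
$I_0$, we continue $\B f$ from $\Rea\xi>\tau$ to the half-planes
$\pm\Ima\xi>\tau$. By (B), each $a_\mu=S_0\hat a_\mu$ belongs to a
quasi-function on $I_0$ whose members are $O(e^{\varepsilon|\zeta|})$ for
all $\varepsilon>0$. Turning the ray, and passing from one member to the
next, we continue $\B a_\mu$ to $\C\setminus(-\infty,0]$.

Suppose that the spectrum contains points with $\Ima\mu>\tau$, and choose
such a $\mu$ with the largest real part. Take $\beta<\Rea\mu$. Then
\[
 \B f(\xi)-\sum_{\Rea\mu'>\beta}\B a_{\mu'}(\xi-\mu')
\]
is holomorphic for $\Rea\xi>\beta$. The function $\B f$ and all terms with
$\mu'\neq\mu$ are holomorphic along the closed ray $\mu+[0,\infty)$.
Therefore $\B a_\mu$ continues from the right to a closed disc
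$|\xi|\leq\delta$.

For small $\varepsilon>0$ and large $t_0$, the function $a_\mu$ is
holomorphic and of type zero in the angle
$|\arg(\zeta-t_0)|\leq2\varepsilon$. So $e^{\xi t_0}\B a_\mu(\xi)$ is
bounded in the region $|\arg\xi|\leq\pi/2+\varepsilon$, $|\xi|\geq\delta$,
and Laplace inversion gives
\[
 a_\mu(t)=\frac1{2\pi i}\int_\Gamma e^{\xi t}\B a_\mu(\xi)\,d\xi,
 \qquad t>t_0,
\]
where $\Gamma$ is the boundary of that region. We may replace the circular
arc of $\Gamma$ by its chord. The new contour lies in
$\Rea\xi\leq-\delta\sin\varepsilon$, so $\gamma_0(a_\mu)<0$. This
contradicts Lemma~\ref{lem:watson}(b). The case $\Ima\mu<-\tau$ is
symmetric.
\end{proof}

\section{Rigidity of exponential expansions}\label{sec:rigidity}

A single strip can contain infinitely many frequencies. We shall find the
same spectrum in two different directions, which forces it to be finite.
An element is \emph{holonomic over} a differential field $\HH$ if a
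nonzero operator in $\HH[D]$ annihilates it.

\begin{prop}\label{prop:finite}
Let $\C\subset\HH\subset\F$ be a differential field, and consider a system
\begin{equation}\label{eq:system}
 L_iy_i=G_i(y),\qquad 1\leq i\leq m.
\end{equation}
Here $0\neq L_i\in\HH[D]$, and $G_i$ is a formal power series over $\HH$
in $y_1,\dots,y_m$ and finitely many of their derivatives, without terms
of degree less than two. Let $J$ be an open interval and $c\in\C$. Suppose
that for all but countably many $\theta\in J$ there is a vector $y$ of
exponential type near the direction $\theta$, possibly depending on
$\theta$, such that
\[
 y_1=e^{-c\zeta}f,\qquad\gamma_\theta(y)<0,\qquad
 \lim_{r\to\infty}\gamma_\theta\bigl(L_iy_i-G_i^{[r]}(y)\bigr)=-\infty,
\]
where $G_i^{[r]}$ is the part of degree at most $r$. Then for uncountably
many $\theta\in J$ there is a summable $\hat f\in\U$, holonomic over
$\HH$, with
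\begin{equation}\label{eq:good}
 \gamma_\theta(f-S_\theta\hat f)=-\infty.
\end{equation}
\end{prop}

\begin{proof}
\emph{The formal solutions.}
Only finitely many frequencies occur in the solutions in $\U$ of the
equations $L_iu=0$. Shrink $J$ so that it has length less than $\pi$, and
so that the height of each nonzero one has constant sign on $J$. Let $V$
be the finite-dimensional space of vectors $C\in\U^m$ with $L_iC_i=0$, all
of whose terms have negative height.

By (A), $L_i$ has a $\C$-linear right inverse $R_i$ that preserves each
$e^{\mu\zeta}\U_0$. For $C\in V$, the equations
\begin{equation}\label{eq:fixed}
 \hat y_i=C_i+R_iG_i(\hat y)
\end{equation}
have a unique solution $\hat y(C)$ with spectrum in the semigroup
generated by the frequencies in $V$. Indeed, the component of frequency
$\mu$ on the right involves only finitely many components of $\hat y$, all
of greater height. This recursion does not depend on $\theta\in J$. It
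shows that each component of $\hat y_i(C)$ is a polynomial in the
coordinates of $C$, with coefficients in $\U$. Each component is holonomic
over $\HH$, because the holonomic elements form a differential
$\HH$-algebra which contains $u$ whenever it contains $L_iu$.

Only countably many series from $\F$ occur in these polynomials and in
\eqref{eq:system}. From now on we discard countably many directions, so
that all these series are summable, the vector $y$ exists, and
Lemma~\ref{lem:linear} applies to every $L_i$.

\smallskip
\noindent\emph{Choosing the constants.}
We claim that $y$ has the expansion $\hat y(C)$ for some $C=C(\theta)$.
Choose $\eta>0$ such that $\gamma_\theta(y)\leq-\eta$ and all heights in
$V$ are at most $-\eta$. Then $y\equiv_{-\eta}\hat y(0)=0$.

Suppose that $y\equiv_\beta\hat y(C)$ with $\beta\leq-\eta$, and put
\[
 \beta'=\beta-\eta,\qquad u=y-S_\theta\hat y(C)^{>\beta'}.
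\]
Then $\gamma_\theta(u)\leq\beta$. Every monomial of $G_i$ has at least two
factors, so $G_i^{[r]}(y)\equiv_{\beta'}G_i(\hat y(C))$ for large $r$.
Since $L_i$ preserves frequencies, it follows that
$\gamma_\theta(L_iu_i)\leq\beta'$. Lemma~\ref{lem:linear} gives
$C'\in V$, with heights in $(\beta',\beta]$, such that
$\gamma_\theta(u-S_\theta C')\leq\beta'$. By \eqref{eq:fixed},
\[
 \hat y(C+C')^{>\beta'}=\hat y(C)^{>\beta'}+C'.
\]
Thus $y\equiv_{\beta'}\hat y(C+C')$. We repeat this step. Once $\beta$ is
below all heights in $V$, we have $C'=0$, so $C$ no longer changes. This
proves the claim.

\smallskip
\noindent\emph{Comparing two directions.}
Let $Z_\mu\subset V$ be the algebraic set on which the component of
frequency $\mu$ in $\hat y_1(C)$ vanishes. Let $Z(C)$ be the intersection
of those $Z_\mu$ that contain $C$. It determines the spectrum of
$\hat y_1(C)$, because $C\in Z_\mu$ if and only if $Z(C)\subset Z_\mu$.
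By Hilbert's basis theorem, $Z(C)$ is the intersection of finitely many
$Z_\mu$. Hence only countably many spectra occur.

Consequently, for uncountably many $\theta$ the expansions
$\hat f=e^{c\zeta}\hat y_1(C(\theta))$ of $f$ have the same spectrum. By
Proposition~\ref{prop:strip}, this spectrum lies in two nonparallel
strips. It is therefore bounded, and so finite. For all these $\theta$ we
obtain $\hat f\in\U$ and \eqref{eq:good}.
\end{proof}

We return to property (R). Since $\chi'(\lambda)\neq0$ and $D$ raises the
order of vanishing at infinity, the equation $Q(\hat w)=0$ can be solved
recursively by a series
\[
 \hat w=\lambda+\sum_{j\geq1}w_j\zeta^{-j/p}\in\F,
\]
where $p$ is a common denominator of the exponents in the coefficients of
$Q$. Let $\HH$ be the differential field generated by $\hat w$ over $\K$.
Write
\[
 Q(\hat w+v)=\Lambda v-G(v),
\]
where $\Lambda\in\HH[D]$ and all terms of $G$ have degree at least two.
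The coefficient of $v$ in $\Lambda v$ has constant term $\chi'(\lambda)$,
so $\Lambda\neq0$.

\begin{lem}\label{lem:decay}
Let $\hat w$ be summable in the direction $\theta$. Suppose that
$u\to\lambda$ and $Q(u)=O(e^{-\varepsilon|\zeta|})$ in a sector containing
$\theta$, where $\varepsilon>0$. Then
$\gamma_\theta(u-S_\theta\hat w)<0$.
\end{lem}

\begin{proof}
Put $v=u-S_\theta\hat w$. The derivatives of $u$ and $S_\theta\hat w$ tend
to zero, and $Q(S_\theta\hat w)=0$. Therefore $Q(u)=\sum b_jD^jv$, where
the $b_j$ are bounded and $b_0\to\chi'(\lambda)$. For a large fixed
$\ell$, Cauchy's estimates give
\[
 |v(\zeta)|\leq\tfrac12\max_{\Delta(\zeta,\ell)}|v|
 +Ce^{-\varepsilon|\zeta|}
\]
in a smaller sector. Starting at $te^{i\theta}$, we can iterate this
inequality $\lfloor\delta t\rfloor$ times, for some fixed small
$\delta>0$. As $v$ is bounded, the result follows.
\end{proof}

Call $\theta$ \emph{good} if $\hat w$ is summable in this direction and
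\eqref{eq:good} holds for some summable $\hat f\in\U$ that is holonomic
over $\HH$. Property (R) concerns only one sector, but good directions
spread from it.

\begin{thm}\label{thm:dense}
The good directions are dense in $\R$. If $\rho=1$ and $Q,Q_j$ have
constant coefficients, then $f$ is an exponential polynomial.
\end{thm}

\begin{proof}
\emph{A first good direction.}
Let $J$ be a short interval of directions in $\Sigma$, and choose $c$ with
$\Rea(ce^{i\theta})>\tau$ on $J$. When $\hat w$ is summable in the
direction $\theta\in J$, the functions
\[
 y_1=e^{-c\zeta}f,\qquad x=f^{-1/(2N)},\qquad v=w-S_\theta\hat w
\]
have negative indicators. For $v$ this is Lemma~\ref{lem:decay}. By
\eqref{eq:normal}, they satisfy
\begin{gather*}
 (D+c-\hat w)y_1=vy_1,\qquad (2ND+\hat w)x=-vx,\\
 \Lambda v=G(v)+\sum_{j\geq1}Q_j(\hat w+v)x^{2j}
\end{gather*}
in the sense of Proposition~\ref{prop:finite}. So $J$ contains a good
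direction.

If $\rho=1$ and the coefficients are constant, then $\hat w=\lambda$, and
we may apply Proposition~\ref{prop:finite} with the field $\C$. Then
$\hat f$ is an exponential polynomial, and $f=\hat f$ by
Lemma~\ref{lem:watson}(a).

\smallskip
\noindent\emph{Propagation.}
It suffices to show that if $\theta$ is good, then the good directions are
dense in $I_\theta$. After clearing denominators, the linear equation for
$\hat f$ reads $A(\hat w,\hat f)=0$. Here $A\in\K\{W,Y\}$ is homogeneous
linear in $Y$ and its derivatives, and $A(\hat w,Y)\neq0$. Let $w^*$ be a
quasi-function on $I_\theta$ attached to $S_\theta\hat w$ by (B).
Lemma~\ref{lem:watson}(a) shows that $Q(w^*)$ and $A(w^*,f)$ are
negligible on all of $I_\theta$.

Take a short open interval $J\subset I_\theta$ on which one member $u$ of
$w^*$ is defined, and choose $c$ as before. If $\hat w$ is summable in the
direction $\theta'\in J$, put $v=u-S_{\theta'}\hat w$ and
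$y_1=e^{-c\zeta}f$. Both have negative indicators, again by
Lemma~\ref{lem:decay}. Up to negligible errors,
\[
 \Lambda v=G(v),\qquad
 e^{-c\zeta}A(\hat w,e^{c\zeta}y_1)
 =e^{-c\zeta}\bigl(A(\hat w,e^{c\zeta}y_1)
                   -A(\hat w+v,e^{c\zeta}y_1)\bigr).
\]
This is a system \eqref{eq:system} over $\HH$. By
Proposition~\ref{prop:finite}, $J$ contains a good direction.
\end{proof}

\section{Descent to rational coefficients}\label{sec:descent}

Each good direction gives a linear equation whose coefficients are formal
series, possibly divergent and possibly dependent on the direction. The
following lemma allows us to compare these equations. The \emph{rank} of a
set over a field is the dimension of its linear span.

\begin{lem}\label{lem:descent}
Let $A,B$ be algebraically closed subfields of an algebraically closed
field $\Omega$ of characteristic zero, and let $A_0=A\cap B$. Let
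$M\subset\Omega$ be a set with $\trdeg A_0(M)/A_0<\infty$. If $M$ has
finite rank over $A$ and over $B$, then it has finite rank over $A_0$.
\end{lem}

\begin{proof}
Recall that algebraically independent extensions of an algebraically
closed field are linearly disjoint. Choose an algebraically closed field
$A'$ between $A_0$ and $A$, of finite transcendence degree over $A_0$,
such that $\trdeg A'(M)/A'=\trdeg A(M)/A$. Then $M$ has the same rank over
$A'$ as over $A$. Doing the same for $B$, we may assume that the algebraic
closure $E$ of the field generated by $A$, $B$ and $M$ has finite
transcendence degree over $A_0$. Enlarge $\Omega$ so that it has infinite
transcendence degree over $E$. Let $\mathcal G$ be the group generated by
$\Aut(\Omega/A)$ and $\Aut(\Omega/B)$.

\smallskip
\noindent\emph{An invariant space of maps.}
Let $\DD$ be the $E$-linear span of the maps
\[
 M\to E,\qquad m\mapsto\delta_1\cdots\delta_jm,\qquad
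 j\geq0,\quad\delta_i\in\Der_{A_0}E.
\]
It is stable under composition with $\Der_{A_0}E$. We show that it is
spanned by maps with values in $A$.

Let $e_1,\dots,e_r\in M$ be a basis of the $A$-span of $M$, and write
$m=\sum a_i(m)e_i$. For any product $\delta$ of $A$-derivations of $E$,
including the empty one, $\delta m=\sum a_i(m)\delta e_i$. The vectors
$(\delta e_1,\dots,\delta e_r)$ span $E^r$. Otherwise their annihilator
would be a nonzero subspace stable under $\Der_AE$. A vector in it with
minimal support and one entry equal to $1$ would be killed by $\Der_AE$.
It would then lie in $A^r$, contrary to the independence of the $e_i$.
Solving a linear system, we find that $a_i\in\DD$.

Let $\DD'$ be the $E$-span of the $A$-valued elements of $\DD$. It
contains the inclusion map $\sum e_ia_i$. It is stable under
$\Der_{A_0}E$, since the restriction of such a derivation to $A$ is an
$E$-linear combination of $A_0$-derivations of $A$, and these extend to
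$E$. Hence $\DD'=\DD$.

Thus the $\Omega$-span of $\DD$ is stable under composition with
$\Aut(\Omega/A)$, and likewise with $\Aut(\Omega/B)$. It therefore
contains the restriction to $M$ of every $\sigma\in\mathcal G$. Writing
this restriction as a finite $\Omega$-linear combination of $E$-valued
maps, we see that
\begin{equation}\label{eq:rank}
 \sigma M\ \text{has finite rank over }E\qquad(\sigma\in\mathcal G).
\end{equation}

\smallskip
\noindent\emph{An independent conjugate.}
Let $t$ be a transcendence basis of $E/A_0$. For a field
$T\subset\Omega$, put $d(T)=\trdeg T(t)/T$. Choose $\sigma\in\mathcal G$
with $d(\sigma E)$ maximal. The group $\Aut(\Omega/\sigma A)$ lies in
$\mathcal G$, and it contains an element $\sigma'$ such that
$\sigma'\sigma E$ is algebraically independent from $t$ over $\sigma A$.
Hence
\[
 d(\sigma A)=d(\sigma'\sigma E)\leq d(\sigma E)\leq d(\sigma A).
\]
So the locus of $t$ over $\sigma E$ coincides with its locus over the
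algebraically closed field $\sigma A$, and is defined over $\sigma A$. In
the same way it is defined over $\sigma B$. Its smallest field of
definition lies in $\sigma A\cap\sigma B=A_0$, so the locus is the whole
affine space. Thus $E$ and $\sigma E$ are linearly disjoint over $A_0$.
By \eqref{eq:rank}, $\sigma M$ has finite rank over $A_0$, and so does
$M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The statement on constant coefficients was proved in
Theorem~\ref{thm:dense}. Put $M=\{f,f',f'',\dots\}$ and $K=\C(z)(M)$. This
field is finitely generated over $\C$, because $f$ is differentially
algebraic.

\smallskip
\noindent\emph{A canonical linear equation.}
Consider the algebraically closed fields between $\C(z)$ and $\overline K$
over which $M$ has finite rank. Let $K_0$ be one of least transcendence
degree. By Lemma~\ref{lem:descent}, it is contained in all the others, so
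it is stable under $\Aut(\overline K/K)$. The monic relation of least
order
\begin{equation}\label{eq:canonical}
 f^{(r)}+a_{r-1}f^{(r-1)}+\dots+a_0f=0,\qquad a_j\in K_0,
\end{equation}
is unique. Hence $a_j\in K$, so the $a_j$ are meromorphic in $\C$. It
remains to prove that they are rational.

Let $\theta$ be good. For a differential polynomial $T$ over $\C(z)$,
\eqref{eq:good} gives $\gamma_\theta(T(f)-S_\theta T(\hat f))=-\infty$. By
the two parts of Lemma~\ref{lem:watson}, $T(f)=0$ if and only if
$T(\hat f)=0$. Thus $f\mapsto\hat f$ defines a differential embedding
$\phi_\theta$ of $K$ into the fraction field of $\U$. Extend it to the
algebraic closures. The set $\phi_\theta M$ has finite rank over $\F$ and
over $\phi_\theta\overline K$, and so over their intersection. By the
minimality of $K_0$,
\begin{equation}\label{eq:formal}
 \phi_\theta(a_j)\in\F\qquad\text{for every good }\theta.
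\end{equation}

\smallskip
\noindent\emph{Growth of the coefficients.}
Let $g=(g_1,\dots,g_m)$ generate, as a field over $\C$, the differential
field generated by $z$ and the $a_j$. After adjoining the reciprocal of a
common denominator, we may assume that
\begin{equation}\label{eq:field}
 g'=X(g)
\end{equation}
with a polynomial map $X\colon\C^m\to\C^m$. Write $g_i=A_i/B$, where $A_i$
and $B\neq0$ belong to $\C[z][M]$. They are entire, and the logarithms of
their maximum moduli are $O(r^\rho)$.

Let $\theta$ be good. By \eqref{eq:formal}, $\phi_\theta(g_i)\in\F$.
Comparing the coefficients of one monomial $e^q\zeta^\alpha(\log\zeta)^j$,
we find summable series $\hat c_i$ and $\hat b\neq0$ with
$\hat b\,\phi_\theta(A_i)=\hat c_i\,\phi_\theta(B)$. Let $b,c_i$ be the
quasi-functions given by (B). By Lemma~\ref{lem:watson}(a), $bA_i-c_iB$ is
negligible on $I_\theta$. By Theorem~\ref{thm:dense}, finitely many such
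intervals cover $[0,2\pi\rho]$. Hence there are $C>0$ and $\rho'>\rho$
such that
\begin{equation}\label{eq:bound}
 |A_i(z)|\leq|z|^C\bigl(|B(z)|+\exp(-|z|^{\rho'})\bigr)
 \qquad\text{for all large }|z|.
\end{equation}

Fix $p>C\deg X$, and let $r=|z_0|$ be large. On the disc $\Delta(z_0,2r)$,
the maximum of $|B|$ is bounded below by a positive constant. On
$\Delta(z_0,4r)$, its logarithm is $O(r^\rho)$. Hadamard's three circles
theorem therefore gives a point $z_1\in\Delta(z_0,r^{-p})$ with
\[
 \log|B(z_1)|\geq-C_1r^\rho\log r,
\]
where $C_1$ does not depend on $z_0$. By \eqref{eq:bound},
$g(z_1)=O(r^C)$. Cauchy's existence theorem for \eqref{eq:field} shows
that $g$ is holomorphic, and stays within distance $1$ of $g(z_1)$, in a
disc about $z_1$ of radius at least a constant times $r^{-C\deg X}$. This
disc contains $z_0$. Thus $g(z_0)=O(|z_0|^C)$ for all large $z_0$, and the
$g_i$ are rational. So \eqref{eq:canonical} has rational coefficients.
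\end{proof}

This also finishes the proof of Theorem~\ref{thm:main}.

\section{Completion of the classification and examples}
\label{sec:classification}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
The form $H$ contains both $Y_0^d$ and $Y_n^d$. So $\chi_\sigma$ is a
nonzero constant for $\sigma<1$ and a nonzero multiple of $\lambda^{nd}$
for $\sigma>1$, while $\chi_1=H(1,\lambda,\dots,\lambda^n)$. The
characteristics are simple.

At a pole of a solution $f$, the monomial $(f^{(n)})^d$ has a pole of
higher order than every other monomial of degree at most $d$. Thus poles
occur only at the zeros of the coefficient of $Y_n^d$. In the autonomous
case there are none. In general $f=g/p$, with $g$ entire and $p$ a monic
polynomial. The substitution replaces $Y_j$ by
$p^{-1}\bigl(Y_j+\sum_{i<j}O(z^{i-j})Y_i\bigr)$, and the added terms have
lower weight for every $\sigma>0$. So $g$ satisfies an equation with the
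same characteristic polynomials, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bb}]
In each of the cases (i)--(iii), $f$ and $f^{(k)}$ lie in a field of
transcendence degree one over $\C(z)$, so they satisfy an equation
\eqref{eq:bb}.

Conversely, let $f$ satisfy \eqref{eq:bb}. It is holonomic by
Propositions~\ref{prop:reduction} and~\ref{prop:key}. We use
Picard--Vessiot theory \cite[Chapter~1]{PS03}. Put $\K_0=\K$, and let $R$
be the Picard--Vessiot ring over $\K_0$ of a linear equation for $f$,
realized by functions in the distant part of $\Sigma$. As $\K_0$ is
algebraically closed, the Galois group $G$ is connected and
$R\cong\K_0\otimes\C[G]$. If $F$ is autonomous, $f$ is an exponential
polynomial. We then take instead $\K_0=\C$ and
$R=\C[z,e^{\pm\mu_1z},\dots,e^{\pm\mu_rz}]\ni f$, with rationally
independent $\mu_j$, so that $G=\mathbb G_a\times\mathbb G_m^r$.

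\smallskip
\noindent\emph{Parametrization.}
Let $R_1$ be the ring of elements of $R$ that are algebraic over
$\K_0(f)$. It contains $f$ and $f^{(k)}$. Since $R$ is normal, the
function $f$ on $G_{\K_0}$ factors through the smooth curve whose function
field is the algebraic closure of $\K_0(f)$ in the fraction field of $R$.
The image is an affine curve with coordinate ring $R_1$. The group $G$ is
generated by subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$, so a
coset of one of them dominates this curve. Consequently
$R_1=\K_0[u,u^{-1}]$ or $R_1=\K_0[u]$ for some $u$.

In the first case $u$ is a unit of $R$. By Rosenlicht's theorem, such a
unit is a character of $G$ times an element of $\K_0$. Thus $u'/u$ is
$G$-invariant and lies in $\K_0$, which is case (iii).

In the second case, write $f=S(u)$ and $f^{(k)}=T(u)$ with
$S,T\in\K_0[X]$, and let $m=\deg S$. The orbit $Gu$ spans a
finite-dimensional complex vector space $V\subset R$. By the Galois
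correspondence, the dimension $e\geq1$ of the orbit is the transcendence
degree of $\K_0(u,u',\dots)$ over $\K_0$. Let $Z\subset\mathbb P(V)$ be
the set of points at infinity of the orbit closure. It is nonempty and has
dimension $e-1$. The polynomial map $v\mapsto S(v)^{(k)}-T(v)$ from $V$ to
$R$ vanishes on the orbit, so its part of highest degree vanishes on $Z$.
Since $R$ is a domain, this gives $\deg T\leq m$.

If $m=1$, then $f^{(k)}=af+b$ with $a,b\in\K_0$. As $f$ is transcendental,
$a$ and $b$ are unique. They are therefore single-valued, and we are in
case (i).

\smallskip
\noindent\emph{The orbit is a curve.}
Let $m\geq2$. Let $s_m,t_m$ be the coefficients of $X^m$ in $S,T$, and put
$c=t_m/s_m$. In $\Sigma$, the function $u$ is exponentially large, so
$f^{(k)}/f-c$ is exponentially small. Hence
$c\sim\lambda^kz^{k(\rho-1)}$. For $[v]\in Z$, the element $Y=s_mv^m$
satisfies $Y^{(k)}=cY$. By (A) and the uniqueness of Picard--Vessiot
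rings, $R$ embeds in $\V$ over $\K_0$. There the last equation has a
fundamental system $Y_1,\dots,Y_k$, where $Y_j$ has the single frequency
$\lambda e^{2\pi ij/k}$. So the frequencies of $Y$ lie on a circle.

Suppose that $v$ has more than one frequency. Take an edge of the convex
hull of its frequencies, and let $\mu_1,\dots,\mu_l$ be the frequencies on
that edge, in order. Since $\V$ is a domain, $v^m$ has nonzero components
with the frequencies
\[
 m\mu_1,\qquad(m-1)\mu_1+\mu_2,\qquad m\mu_l .
\]
These are three distinct points on a line, and cannot lie on a circle.
Therefore $s_mv^m$ is a constant multiple of one $Y_j$. It follows that
$Z$ is finite and $e=1$.

Now $u'$ is algebraic over $\K_0(u)$, so $u'\in R_1=\K_0[u]$. The argument
which gave $\deg T\leq m$ shows that this polynomial has degree at most
one. This is case (ii).
\end{proof}

We end with three examples. The first shows that the solutions in
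Theorem~\ref{thm:main} need not be elementary. The product
$\operatorname{Ai}\cdot\operatorname{Bi}$ of the Airy functions satisfies
\[
 2yy''-y'^2-4zy^2+\pi^{-2}=0 .
\]
The characteristic polynomials are $-4$, $\lambda^2-4$ and $\lambda^2$,
and the linear equation is $y'''=4zy'+2y$. The other two examples show
that simplicity of the roots is needed.

\begin{prop}\label{prop:sharp}
Each conclusion of Theorem~\ref{thm:main} fails for some equation whose
characteristic polynomials are all nonzero and have nonzero roots of
multiplicity at most two.
\end{prop}

\begin{proof}
The Bessel function $J_0$ is not an exponential polynomial. Eliminating
$z$ from $z(y''+y)+y'=0$ and its derivative gives the autonomous equation
\[
 (y''+y)(2y''+y)-y'(y'''+y')=0 .
\]
Its characteristic polynomials are $1$, $(\lambda^2+1)^2$ and $\lambda^4$.

Next, the function $f=\sin(\pi z^2)/\sin(\pi z)$ is entire. Put $w=f'/f$,
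\[
 A=w^2-w'-4\pi^2z^2+\pi^2,\qquad B=2w-1/z .
\]
A direct calculation gives $A/B=2\pi z\cot(\pi z^2)$. The Riccati equation
for this function becomes
\[
 A'B-AB'+A^2-AB/z+4\pi^2z^2B^2=0 .
\]
After multiplication by $z^2f^4$, this is an equation \eqref{eq:ade} for
$f$. Its characteristic polynomials for $\sigma<2$, $\sigma=2$ and
$\sigma>2$ are $16\pi^4$, $(\lambda^2+4\pi^2)^2$ and $\lambda^4$.

The functions $z$, $e^{\pi iz}$ and $e^{\pi iz^2}$ are algebraically
independent. So multiplying $e^{\pi iz}$ by $i$ and fixing the other two
is a differential automorphism of the field they generate. A linear
equation for $f$ over $\C(z)$ would therefore also hold for
$\sin(\pi z^2)/\cos(\pi z)$. This function has infinitely many poles, so
$f$ is not holonomic.
\end{proof}

\begin{thebibliography}{ENZ26}

\bibitem[Boa54]{Boa54}
R.~P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

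\bibitem[Bra92]{Bra92}
B.~L.~J. Braaksma, Multisummability of formal power series solutions of
nonlinear meromorphic differential equations, \emph{Ann. Inst. Fourier}
\textbf{42} (1992), 517--540.

\bibitem[Cha12]{Cha12}
Z.~Chatzidakis, A note on canonical bases and one-based types in
supersimple theories, arXiv:1201.0134.

\bibitem[Cos98]{Cos98}
O.~Costin, On Borel summation and Stokes phenomena for rank-1 nonlinear
systems of ordinary differential equations, \emph{Duke Math. J.}
\textbf{93} (1998), 289--344.

\bibitem[ELN09]{ELN09}
A.~Eremenko, L.~W. Liao and T.~W. Ng, Meromorphic solutions of higher
order Briot--Bouquet differential equations, \emph{Math. Proc. Cambridge
Philos. Soc.} \textbf{146} (2009), 197--206.

\bibitem[ENZ26]{ENZ26}
A.~Eremenko, T.~W. Ng and T.~Zhang, Entire solutions of higher order
Briot--Bouquet equations, arXiv:2610.20438.

\bibitem[Hay96]{Hay96}
W.~K. Hayman, The growth of solutions of algebraic differential equations,
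\emph{Rend. Lincei Mat. Appl.} \textbf{7} (1996), 67--73.

\bibitem[Mal13]{Mal13}
J.~Malmquist, Sur les fonctions \`a un nombre fini de branches d\'efinies
par les \'equations diff\'erentielles du premier ordre, \emph{Acta Math.}
\textbf{36} (1913), 297--343.

\bibitem[Mar26]{Mar26}
D.~Marques, Eremenko's conjecture on higher-order Briot--Bouquet
equations, arXiv:2610.19243.

\bibitem[MR92]{MR92}
B.~Malgrange and J.-P. Ramis, Fonctions multisommables, \emph{Ann. Inst.
Fourier} \textbf{42} (1992), 353--368.

\bibitem[PS03]{PS03}
M.~van der Put and M.~F. Singer, \emph{Galois Theory of Linear
Differential Equations}, Springer, Berlin, 2003.

\bibitem[RS94]{RS94}
J.-P. Ramis and Y.~Sibuya, A new proof of multisummability of formal
solutions of non linear meromorphic differential equations, \emph{Ann.
Inst. Fourier} \textbf{44} (1994), 811--848.

\bibitem[Val23]{Val23}
G.~Valiron, \emph{Lectures on the General Theory of Integral Functions},
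Privat, Toulouse, 1923.

\bibitem[Wit55]{Wit55}
H.~Wittich, \emph{Neuere Untersuchungen \"uber eindeutige analytische
Funktionen}, Springer, Berlin, 1955.

\bibitem[Yan21]{Yan21}
A.~Ya. Yanchenko, On entire solutions of a class of second-order algebraic
differential equations, \emph{Mat. Zametki} \textbf{110} (2021), no.~2,
297--308.

\bibitem[Yan22]{Yan22}
A.~Ya. Yanchenko, One advance in the proof of the conjecture on
meromorphic solutions of Briot--Bouquet type equations, \emph{Izv. Ross.
Akad. Nauk Ser. Mat.} \textbf{86} (2022), no.~5, 197--208.

\bibitem[YP19]{YP19}
A.~Ya. Yanchenko and V.~A. Podkopaeva, On some properties of first order
algebraic differential equations, \emph{Sib. \`Elektron. Mat. Izv.}
\textbf{16} (2019), 893--901.

\end{thebibliography}

\end{document}
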